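\documentclass[12pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\Q}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\title{\textbf{\large CURVATURE-DIMENSION CONDITION, COMMUTING FLOWS AND FLATS
IN THE TANGENTS OF METRIC MEASURE SPACES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

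\begin{document}
\maketitle

\begin{abstract}
We prove a Frobenius theorem for arbitrary $\CD(K,N)$ spaces: at almost every
point, some tangent is foliated by isometric copies of a normed space whose
dimension is the full Cheeger dimension of that tangent. Nothing is assumed
about branching, densities, uniqueness of tangents or regularity of norms. As a
consequence, no distance that is bi-Lipschitz equivalent to a genuinely
sub-Riemannian one satisfies $\CD(K,N)$, for any measure, and a finitely
generated group quasi-isometric to a $\CD(0,N)$ space is virtually abelian.
\end{abstract}

\noindent\textbf{\textit{Keywords---}} Curvature-dimension condition,
Sub-Finsler geometry, Tangent cones

\noindent\textbf{\textit{MSC (2020)---}} 53C23, 53C17, 49Q22

\tableofcontents

\section{Introduction}

In a sub-Finsler space, motion is restricted to a family of admissible
directions and speed is measured by a norm. What distinguishes such a space from
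a Finsler one is that the admissible directions cannot be integrated. The
question of integrability makes sense on every doubling space with a Poincar\'e
inequality, where the admissible directions are supplied by Cheeger's
differentiable structure \cite{Che99}. We study it here under the
curvature-dimension condition $\CD(K,N)$ of Lott--Villani and Sturm
\cite{LV09,Stu06}.

The first sign that curvature bounds enforce integrability was Juillet's theorem
that the Heisenberg group is not a $\CD$ space \cite{Jui09}. It was extended to
sub-Riemannian manifolds in \cite{Jui21,RS23,NP25}. The sub-Finsler problem was
taken up by Borza and Tashiro \cite{BT23}, who found that the regularity of the
norm matters a great deal: the $\ell^p$-Heisenberg group satisfies a measure
contraction property $\MCP(K,N)$ exactly when $1<p\le2$. The failure of
$\CD(K,N)$ for every norm was proved for the first Heisenberg group in
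\cite{BMRT24}. Very recently, Magnabosco and Rossi \cite{MR26} proved it for all
non-abelian Carnot groups, with left-invariant norms and Haar measures.

A principal motivation for these works is the structure theory of $\CD$ spaces.
In the infinitesimally Hilbertian case, the splitting theorem produces a
Euclidean tangent at almost every point \cite{GMR15}, and then rectifiability
\cite{MN19}. For general $\CD$ spaces the isometric splitting theorem is false,
and rectifiability is a central open problem. It is known for non-collapsed
spaces \cite{Li26}, and for spaces with unique tangents and positive finite
densities \cite{MMR25,MR26}. In the second case, uniqueness makes the tangents
Carnot groups. Without it, a tangent has no known group structure, nor any smooth
structure in which to compute a bracket.

Our main result holds on every $\CD(K,N)$ space. Throughout, $N<\infty$ and
reference measures have full support. If $\pi:Y\to V$ is a map to a normed space,
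a \emph{flat} is an isometric embedding $\sigma:V\to Y$ such that
$\pi\circ\sigma=\mathrm{id}$.

\begin{main}[Integrability]\label{A}
Let $X$ be a $\CD(K,N)$ space. At almost every $x\in X$ there are a measured
Gromov--Hausdorff tangent $(Y,\sfd,\m)$, a finite-dimensional normed space $V$
and a metric submersion $\pi:Y\to V$ with the following properties.
\begin{enumerate}[label=\normalfont\arabic*),nosep]
\item The map $\pi$ is a Cheeger chart on all of $Y$, and $k=\dim V$ is at least
the Cheeger dimension of $X$ at $x$.
\item Every point of $Y$ lies on a flat.
\item There is a measure $\nu$ on the set $Z$ of flats such that
$(w,\sigma)\mapsto\sigma(w)$ is an isomorphism of measure spaces from
$(V\times Z,\mathcal L^k\otimes\nu)$ to $(Y,\m)$.
\end{enumerate}
\end{main}

The theorem is false under the measure contraction property, as the
$\ell^p$-Heisenberg groups with $1<p\le2$ show. The existence of a bi-Lipschitz
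copy of $\R^k$ in a tangent does not depend on the measure, and survives
bi-Lipschitz changes of the distance. This gives the following extension of the
theorem of \cite{MR26}, which our proof does not use.

\begin{main}[Bi-Lipschitz and quasi-isometric obstructions]\label{B}
\leavevmode
\begin{enumerate}[label=\normalfont\arabic*),nosep]
\item No tangent of a $\CD(K,N)$ space, at any point, is bi-Lipschitz equivalent
to a non-abelian Carnot group.
\item Let $M$ be a sub-Riemannian manifold whose distribution has rank less than
$\dim M$ on a non-empty open set. No distance locally bi-Lipschitz equivalent to
that of $M$ satisfies $\CD(K,N)$, for any measure.
\item A finitely generated group that is quasi-isometric to a $\CD(0,N)$ space is
virtually abelian.
\end{enumerate}
\end{main}

One expects the tangent in Theorem~\ref{A} to consist of a single flat. We do not
prove this in general, and we do not settle rectifiability. What remains to be
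excluded for this tangent is that Lipschitz curves pass from one leaf to another,
as they may for a continuous distribution that is integrable but not uniquely so.
We exclude it under a qualitative condition on the norm, satisfied for instance
by $\ell^p$ for all $1<p<\infty$.

\begin{main}[Normed tangents]\label{C}
In Theorem~\ref{A}, suppose that the squared dual norm of $V$ has an invertible
Alexandrov Hessian on a set of positive measure. Then $\pi$ is an isometry and
$\pi_\#\m$ is a multiple of $\mathcal L^k$.
\end{main}

The proof concerns the constant vector fields $X_v$, $v\in V$, of the chart
$\pi$. Curvature is used only in Section~\ref{sec:energy}, where we prove a sharp
energy inequality for the Hopf--Lax flow. It rests on a Jacobian bound for
solutions of obstacle problems. For the related propagation of Laplacian bounds
in Hilbertian spaces see \cite{MS21,Gig22}, and for obstacle problems in $\CD$
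spaces see \cite{GM15}. In Section~\ref{sec:flows} we construct the flow of $X_v$
for extreme directions $v$, in the spirit of DiPerna--Lions \cite{DL89}. We show
that it commutes with $X_w$ when $w$ is a direction in which the norm is least
curved at $v$. There are enough such pairs for all brackets to vanish weakly.
Rescalings of the dual energy, selected through its distributional Hessian, are
also the starting point of \cite[Section~3]{MR26}, and Lemma~\ref{lem:span} is a
close relative of Proposition~3.2 there.

Weakly vanishing brackets do not make flows commute, as one sees on the branched
double cover of the plane (Nelson's phenomenon \cite{Nel59}).
Section~\ref{sec:strong} closes this gap. There we approximate transported
functions with an error $o(\eps)$ in the equation and with Lipschitz constants
$O(1/\eps)$. This is exactly the critical balance for a commutator argument of
the kind used for Onsager's conjecture \cite{CET94}. The three theorems are
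deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}

\subsection{Curvature-dimension condition and tangents}

We refer to \cite{Stu06,Vil09} for the definition of $\CD(K,N)$, and disregard
the one-point space. A \emph{metric submersion} is a $1$-Lipschitz map
$\pi:Y\to V$ such that, for all $y\in Y$ and $w\in V$, some $y'\in\pi^{-1}(w)$
satisfies $\sfd(y,y')=\|w-\pi y\|$. We use the following known facts.

\begin{enumerate}[label=(F\arabic*)]
\item A $\CD(K,N)$ space is proper, geodesic and locally doubling, and supports a
local Poincar\'e inequality. It has tangents at every point, and they are
$\CD(0,N)$. So are the blow-downs of a $\CD(0,N)$ space \cite{Stu06,Vil09,Raj12}.
\item In a $\CD(0,N)$ space, the doubling and $(1,1)$-Poincar\'e inequalities
hold at all scales, with constants depending only on $N$. Two probability
measures with finite second moments and finite entropy
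$\Ent(\rho\m)=\int\rho\log\rho\dd\m$ are joined by a $W_2$-geodesic along which
$\Ent(\mu_\tau)\le(1-\tau)\Ent(\mu_0)+\tau\Ent(\mu_1)$ \cite{Stu06,Vil09,Raj12}.
\item For almost every $x\in X$, every tangent, at any point, of a tangent of $X$
at $x$ is again a tangent of $X$ at $x$ \cite[Theorem~3.2]{GMR15}.
\item Up to a null set, $X$ is a countable union of charts $(U,\varphi)$, where
$\varphi:X\to\R^n$ is Lipschitz and every Lipschitz function has a unique
differential with respect to $\varphi$ almost everywhere on $U$. The
\emph{Cheeger dimension} $n$ is bounded in terms of $N$ \cite{Che99}.
\item At almost every point of an $n$-dimensional chart, the blow-ups of
$\varphi$ are metric submersions $\pi:Y\to V$ onto an $n$-dimensional normed
space. For each unit vector $v\in V$, the measure of $Y$ is a superposition of
the arclength measures of unit speed lines $\gamma:\R\to Y$ with
$(\pi\circ\gamma)'\equiv v$ \cite[Theorem~1.11]{CKS16}.
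\end{enumerate}

\begin{definition}
A \emph{linearised space} is a $\CD(0,N)$ space $(Y,\sfd,\m)$ with a metric
submersion $\pi$ onto a finite-dimensional normed space $V$, such that the
following hold. Every Lipschitz function $f$ has, at almost every $y$, a
differential $df(y)\in V^*$:
\[
f(y')=f(y)+\langle df(y),\pi y'-\pi y\rangle+o(\sfd(y,y')).
\]
Moreover, the derivatives $X_vf:=\langle df,v\rangle$ satisfy
\begin{equation}\label{div}
\int X_vf\dd\m=0\qquad\text{for all }v\in V,\ f\in\Lip_c(Y).
\end{equation}
\end{definition}

\begin{proposition}\label{prop:lin}
At almost every point $x$, a $\CD(K,N)$ space has a linearised tangent for which
$\dim V$ is at least the Cheeger dimension at $x$.
\end{proposition}

\begin{proof}
Take $x$ as in (F3) and (F5), and let $\pi:Y\to V$ be given by (F5). A non-zero
linear function of $\pi$ has positive slope everywhere. Hence the differential of
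$\pi$ has rank $\dim V$ in every chart of $Y$. If some chart of positive measure
has dimension greater than $\dim V$, we apply (F5) to it and replace $Y$ by the
resulting tangent. By (F3) this is still a tangent at $x$, and by (F4) the
procedure stops. At that stage the differential of $\pi$ is invertible in every
chart, so $\pi$ is itself a chart. Finally, \eqref{div} follows by integrating
$(f\circ\gamma)'=X_vf(\gamma)$ over the lines in (F5).
\end{proof}

Until Section~\ref{sec:proofs}, we fix a linearised space. Since $\pi$ is a
submersion, both the slope and the descending slope of $f$ equal $\|df\|_*$ at
points of differentiability. The differential obeys the chain rule and vanishes
almost everywhere on level sets. For functions of $(t,y)$, the symbol $d$ refers
to $y$ only, and we write
\[
R_v:=\partial_t+X_v.
\]

\subsection{Sections of the norm}

We fix a Euclidean norm $|\cdot|$ on $V$, which we use to identify $V^*$ with $V$
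and to measure diameters. Set
\[
H(p):=\tfrac12\|p\|_*^2,\qquad
L_\ell(\beta):=\tfrac12\|\beta\|^2+H(\ell)-\langle\ell,\beta\rangle\ge0 .
\]
The zero set of $L_\ell$ is the subdifferential $\partial H(\ell)$, on which
$\|\beta\|=\|\ell\|_*$. For $v\in\partial H(\ell)$, let
\begin{equation}\label{h}
h_{\ell,v}(p):=H(\ell+p)-H(\ell)-\langle p,v\rangle
=\sup_\beta\big(\langle p,\beta-v\rangle-L_\ell(\beta)\big)\ge0 .
\end{equation}
A \emph{section} is a set $S(\ell,\theta):=\{L_\ell\le\theta\}$ with $\theta>0$.
It is compact and convex.

\section{Energy of the Hopf--Lax flow}\label{sec:energy}

\subsection{An entropy inequality at an endpoint}

Fix a point $o\in Y$.

\begin{lemma}\label{lem:ent}
Let $s,t>0$, let $\psi$ be Lipschitz, and let $\nu$ be a probability measure with
bounded density and bounded support. The functional
\[
\mathcal J(\mu):=\int\psi\dd\mu+\frac1{2t}W_2^2(\mu,\nu)+s\Ent(\mu)
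\]
has a minimiser $\mu=\rho\m$, where $\rho=e^{(\zeta-\psi)/s}$ has Gaussian decay,
$\zeta$ is locally Lipschitz and $d\zeta$ has linear growth. It satisfies
\begin{equation}\label{ent}
\Ent(\mu)-\Ent(\nu)\le\frac ts\int\big(H(d\psi)-H(d\zeta)\big)\dd\mu .
\end{equation}
If $|\psi|\le A(1+\sfd(o,\cdot))$, then $\sup\rho$ is bounded in terms of
$A,s,t,\nu$.
\end{lemma}

\begin{proof}
Write $\bar\zeta(y):=\inf_x(\zeta(x)+\sfd(x,y)^2/2t)$ and $r:=\sfd(o,\cdot)$, and
suppose that $r\le r_0$ on $\supp\nu$. By Kantorovich duality,
$W_2^2(\mu,\nu)/2t$ is the supremum of $\int\bar\zeta\dd\nu-\int\zeta\dd\mu$ over
the functions with $\zeta(o)=0$ and
\[
\zeta\le\frac{2r_0r-r^2}{2t},\qquad
|\zeta(x)-\zeta(x')|\le\frac{r(x)+r(x')+2r_0}{2t}\,\sfd(x,x').
\]
Indeed, these bounds hold for every supremum of functions
$\mathrm{const}-\sfd(\cdot,y)^2/2t$, $y\in\supp\nu$, that vanishes at $o$. They
define a convex set, compact for locally uniform convergence, on which the dual
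functional is concave and upper semicontinuous. The minimax theorem gives a
$\zeta$ in this set with
\[
\inf\mathcal J=\int\bar\zeta\dd\nu-s\log\int e^{(\zeta-\psi)/s}\dd\m .
\]
Add a constant to $\zeta$ so that $\mu:=e^{(\zeta-\psi)/s}\m$ is a probability
measure. The stated bounds on $\rho$ and $\zeta$ are then clear. For any
competitor $\mu'$, with an optimal coupling $\kappa$ to $\nu$,
\[
\mathcal J(\mu')-\inf\mathcal J=s\Ent(\mu'|\mu)
+\int\Big(\zeta(x)+\frac{\sfd(x,y)^2}{2t}-\bar\zeta(y)\Big)\dd\kappa .
\]
Both terms are non-negative, and the last integrand is lower semicontinuous.
Hence minimising sequences converge to $\mu$, the measure $\mu$ is a minimiser,
and the integrand vanishes almost everywhere for each optimal coupling of $\mu$
and $\nu$.

Represent the geodesic $(\mu_\tau)$ from $\mu$ to $\nu$ given by (F2) by a
measure $\Pi$ on geodesics, and let $D=\sfd(\gamma_0,\gamma_1)$. For $\Pi$-almost
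every $\gamma$, the point $\gamma_0$ minimises
$\zeta+\sfd(\cdot,\gamma_1)^2/2t$. Therefore
\[
\zeta(\gamma_\tau)-\zeta(\gamma_0)\ge(2\tau-\tau^2)D^2/2t,\qquad
\|d\zeta(\gamma_0)\|_*\le D/t .
\]
Since $\Ent(\mu_\tau)\ge\int\log\rho\dd\mu_\tau$, we obtain
\begin{align*}
s\big(\Ent(\nu)-\Ent(\mu)\big)
&\ge\liminf_{\tau\to0}\frac1\tau\int
\big[(\zeta-\psi)(\gamma_\tau)-(\zeta-\psi)(\gamma_0)\big]\dd\Pi\\
&\ge\int\Big(\frac{D^2}t-D\|d\psi(\gamma_0)\|_*\Big)\dd\Pi
\ge\frac t2\int\Big(\frac{D^2}{t^2}-\|d\psi(\gamma_0)\|_*^2\Big)\dd\Pi ,
\end{align*}
which implies \eqref{ent}.
\end{proof}

\subsection{Obstacle problems}

Fix $\ell\in V^*$ and $v\in\partial H(\ell)$, and write $h=h_{\ell,v}$. Let
$g\in\Lip_c(Y)$ satisfy $-1\le g\le0$ and $\Lip g\le1$. For $\lambda\ge0$ we
minimise
\[
F_\lambda(\chi):=\int h(d\chi)\dd\m+\lambda\int\chi\dd\m
\]
over Lipschitz functions with $g\le\chi\le0$. By convexity and Mazur's lemma,
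some minimising sequence converges in $L^2$. We call its limit $\chi_\lambda$,
and set $E_\lambda:=\inf F_\lambda-\lambda\int\chi_\lambda$. For $\lambda=0$ we
take $\chi_0=0$, so that $E_0=0$. If $\lambda<\lambda'$, then
\[
F_\lambda(\chi\vee\chi')+F_{\lambda'}(\chi\wedge\chi')
=F_\lambda(\chi)+F_{\lambda'}(\chi')-(\lambda'-\lambda)\int(\chi'-\chi)_+ .
\]
Applied to the two minimising sequences, this shows that
$\chi_{\lambda'}\le\chi_\lambda$. Testing $F_\lambda$ with the minimising
sequence of $F_{\lambda'}$, and with $g$, gives
\begin{equation}\label{compare}
\lambda\int(\chi_\lambda-\chi_{\lambda'})\le E_{\lambda'}-E_\lambda,\qquad
E_\lambda+\lambda\int(\chi_\lambda-g)\le\int h(dg).
\end{equation}

Consider the cost
\[
c_t(x,y):=\frac{\sfd(x,y)^2}{2t}-\langle\ell,\pi y-\pi x\rangle+tH(\ell)
\ge\frac{(\sfd(x,y)-t\|\ell\|_*)^2}{2t}.
\]
For each $y$ it vanishes at some $x$ with $\pi x=\pi y-tv$. For measurable $\chi$
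with $g\le\chi\le0$, the function
\[
\Q_t\chi(y):=\operatorname*{ess\,inf}_x\big(\chi(x)+c_t(x,y)\big)
\]
is thus non-positive, Lipschitz and compactly supported, and $\Q_t0=0$. By
continuity in $y$, the inequality $\Q_t\chi(y)\le\chi(x)+c_t(x,y)$ holds for all
$y$ and all $x$ outside a single null set.

\begin{lemma}\label{lem:abp}
If $\lambda,t>0$ and $\chi_\lambda\le\chi'\le0$, then
\[
\int(\Q_t\chi'-\Q_t\chi_\lambda)\dd\m\le e^{t\lambda}\int(\chi'-\chi_\lambda)\dd\m .
\]
\end{lemma}

\begin{proof}
Write $\chi=\chi_\lambda$, and let $\chi^n\to\chi$ be the minimising sequence. Let
$\nu$ be as in Lemma~\ref{lem:ent}, and let $\mathcal C(\mu)$ be the optimal
$c_t$-cost of transporting $\mu$ to $\nu$. We claim that some $\mu$ satisfies
\begin{equation}\label{claim}
\Ent(\mu)\le\Ent(\nu)+t\lambda,\qquad
\int\chi\dd\mu+\mathcal C(\mu)\le\int\Q_t\chi\dd\nu .
\end{equation}

Apply Lemma~\ref{lem:ent} to $\psi=\langle\ell,\pi\rangle+\chi^n$. It gives a
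minimiser $\mu_{n,s}=\rho\m$ of $\int\chi^n\dd\mu+\mathcal C(\mu)+s\Ent(\mu)$,
where $\rho=e^{(\xi-\chi^n)/s}$ and $\xi=\zeta-\langle\ell,\pi\rangle$. By
\eqref{div} and a cut-off, $\int X_v(\xi-\chi^n)\rho=s\int X_v\rho=0$. So
\eqref{ent} reads
\[
\Ent(\mu_{n,s})-\Ent(\nu)\le\frac ts\int\big(h(d\chi^n)-h(d\xi)\big)\rho\dd\m .
\]
Choose $\tau>0$, independent of $n$, with $\tau\rho\le s$. Then
$d(\chi^n+\tau\rho)$ is the convex combination
$(1-\tau\rho/s)d\chi^n+(\tau\rho/s)d\xi$. The function $(\chi^n+\tau\rho)\wedge0$
is a competitor, and $h\ge0$, so
\[
\inf F_\lambda\le F_\lambda(\chi^n)
+\frac\tau s\int\big(h(d\xi)-h(d\chi^n)\big)\rho\dd\m+\tau\lambda .
\]
It follows that $\limsup_n\Ent(\mu_{n,s})\le\Ent(\nu)+t\lambda$ for every $s$.

For each $j$ there is a measure $\mu_j'$ with bounded density and support such
that $\int\chi\dd\mu_j'+\mathcal C(\mu_j')\le\int\Q_t\chi\dd\nu+1/j$. To build it,
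divide $\supp\nu$ into finitely many small cells, and assign to each a set of
positive measure on which the essential infimum is nearly attained. Choose
$s_j\to0$ with $s_j\Ent(\mu_j')\to0$, then $n_j$ large, and compare
$\mu_j:=\mu_{n_j,s_j}$ with $\mu_j'$. Since $c_t$ grows quadratically and
$\Ent(\mu)\ge-C-\int\sfd(o,\cdot)\dd\mu$, the $\mu_j$ have bounded second moments,
and
\[
\limsup_j\Ent(\mu_j)\le\Ent(\nu)+t\lambda,\qquad
\limsup_j\Big(\int\chi^{n_j}\dd\mu_j+\mathcal C(\mu_j)\Big)\le\int\Q_t\chi\dd\nu .
\]
Their densities are tight and equi-integrable, so a subsequence converges weakly
in $L^1$ to some $\mu$, and $\int\chi^{n_j}\dd\mu_j\to\int\chi\dd\mu$. Lower
semicontinuity gives \eqref{claim}.

Now let $a>0$, and let $\nu$ be the normalised restriction of $\m$ to the bounded
open set $\Omega=\{\Q_t\chi'-\Q_t\chi>a\}$, if this is non-empty. By
\eqref{claim}, an optimal coupling of $\mu$ and $\nu$ is concentrated on pairs
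with $\Q_t\chi(y)=\chi(x)+c_t(x,y)$. For almost all of these,
$\chi'(x)-\chi(x)\ge\Q_t\chi'(y)-\Q_t\chi(y)>a$. Jensen's inequality yields
\[
-\log\m\{\chi'-\chi>a\}\le\Ent(\mu)\le-\log\m(\Omega)+t\lambda .
\]
Thus $\m(\Omega)\le e^{t\lambda}\m\{\chi'-\chi>a\}$, and we integrate in $a$.
\end{proof}

\subsection{The energy inequality}

\begin{proposition}\label{prop:energy}
Let $\ell,v,g$ be as above and let $\Lambda>0$. There is a function
$U:[0,1]\times Y\to[\min g,0]$, with Lipschitz constant bounded in terms of
$\|\ell\|_*$ only, and supported within distance $\|\ell\|_*+2$ of $\supp g$, such
that
\begin{equation}\label{sub}
R_vU\le-h(dU),\qquad R_\beta U\le L_\ell(\beta)\quad\text{for all }\beta\in V
\end{equation}
almost everywhere. For $t\in(0,1]$ with $t\ge\|g\|_\infty$, it satisfies
\begin{equation}\label{energy}
\frac{e^{-t\Lambda}}t\int_0^t\!\!\int|R_vU|+\Lambda\|U_0-g\|_1\le\int h(dg)\dd\m .
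\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda_j=j\Lambda/n$ and $m_j=\int(\chi_{\lambda_{j-1}}-\chi_{\lambda_j})$.
Summing Lemma~\ref{lem:abp} over $j=1,\dots,n$ and using \eqref{compare}, we find
\[
\int(\chi_\Lambda-\Q_t\chi_\Lambda)\le\sum_j(e^{t\lambda_j}-1)m_j
\le te^{t\Lambda}\sum_j\lambda_jm_j
\le te^{t\Lambda}\Big(E_\Lambda+\frac\Lambda n\|g\|_1\Big).
\]
Hence $\int(\chi_\Lambda-\Q_t\chi_\Lambda)\le te^{t\Lambda}E_\Lambda$.

Let $M=2\|\ell\|_*+2$, and define
\[
U_0(x):=\operatorname*{ess\,inf}_{x'}\big(\chi_\Lambda(x')+M\sfd(x,x')\big),
\qquad U_t:=\Q_tU_0 .
\]
Then $g\le U_0\le\chi_\Lambda$, so $U_t\le\Q_t\chi_\Lambda$. The lower bound on
$c_t$ gives the assertion on the support. It also shows that
$c_t(\cdot,y)\wedge t$ has slope at most $M$, and so is $M$-Lipschitz. For
$t\ge\|g\|_\infty$, this implies
\[
U_t(y)\ge\operatorname*{ess\,inf}_{x'}\big(\chi_\Lambda(x')+c_t(x',y)\wedge t\big)
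\ge\min\{\Q_t\chi_\Lambda(y),\,t-\|g\|_\infty\}=\Q_t\chi_\Lambda(y).
\]
For these $t$, we conclude that $\int(U_0-U_t)\le te^{t\Lambda}E_\Lambda$.

The function $u=U+\langle\ell,\pi\rangle-tH(\ell)$ is the usual Hopf--Lax
evolution of $U_0+\langle\ell,\pi\rangle$. It is therefore Lipschitz, with a
constant controlled by $M$, and satisfies $\partial_tu+H(du)\le0$ almost
everywhere \cite[Section~3]{AGS14}. By \eqref{h}, this is \eqref{sub}. In
particular $R_vU\le0$, so $\int_0^t\!\int|R_vU|=\int(U_0-U_t)$ by \eqref{div}. Now
\eqref{energy} follows from the second inequality in \eqref{compare}.
\end{proof}

\section{Flows and weak commutation}\label{sec:flows}

\subsection{Flows along extreme directions}

\begin{lemma}\label{lem:section}
Let $S$ be a section of diameter $a$ contained in $\{|\beta|\le r_0\}$. There are
$\beta_0\in S$ and $C=C(r_0,V)$ with the following property. If $f\in\Lip_c(Y)$,
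$f\le0$ and $\eta>C(\|f\|_\infty+\Lip f)$, there is a Lipschitz function
$G:[0,1]\times Y\to[\min f,0]$, supported within distance $C$ of $\supp f$, with
\[
\|G_0-f\|_1+\|R_{\beta_0}G\|_1\le\frac{3a}\eta\int|df|^2\dd\m,\qquad
R_\beta G\le\eta a\quad\text{for all }\beta\in S .
\]
\end{lemma}

\begin{proof}
Let $S=S(\ell,\theta)$ and $c\in\partial H(\ell)$. Let $\beta_0$ maximise
$\theta|\beta-c|^2/2a^2-L_\ell(\beta)$ on $S$. The maximum is non-negative, so
$L_\ell(\beta_0)\le\theta/2$ and $\beta_0$ is interior to $S$. With
$p_0=\theta(\beta_0-c)/a^2$, maximality means that
\[
L_\ell(\beta)-L_\ell(\beta_0)-\langle p_0,\beta-\beta_0\rangle
\ge\frac\theta{2a^2}|\beta-\beta_0|^2\qquad\text{on }S .
\]
Thus $\beta_0\in\partial H(\ell')$ for $\ell'=\ell+p_0$, and the left-hand side is
$L_{\ell'}(\beta)$. As $|p_0|\le\theta/a$, we have $L_{\ell'}\le2\theta$ on $S$.

Let $|p|\le\theta/8a$, and consider the convex set
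$P=\{\beta:L_{\ell'}(\beta)\le\langle p,\beta-\beta_0\rangle\}$, which contains
$\beta_0$. On $P\cap S$ we have $|\beta-\beta_0|\le a/4$, and so
$L_\ell(\beta)\le\theta/2+(|p_0|+|p|)a/4<\theta$. Hence $P\subset S$, and
\eqref{h} gives $h_{\ell',\beta_0}(p)\le a^2|p|^2/2\theta$.

Let $\eps=2\theta/\eta a$. The ratio $\theta/a$ is at most the Lipschitz constant
of $L_\ell$ on $S$. So, for a suitable $C$, we have $\eps|df|\le\theta/8a$ and
$\eps(\|f\|_\infty+\Lip f)\le1$. Apply Proposition~\ref{prop:energy} to $\ell'$,
$\beta_0$ and $g=\eps f$, with $\Lambda=t=1$, and take $G=U/\eps$.
\end{proof}

We call $v\in V$ \emph{admissible} if it belongs to sections of arbitrarily small
diameter. For example, $\nabla H(\ell)$ is admissible whenever it exists. An
\emph{approximating sequence} for $f$, with velocity $v$, is a uniformly bounded
sequence of Lipschitz functions $G^n$ on $[0,1]\times Y$, supported in a fixed
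compact set, such that $G^n_0\to f$ and $R_vG^n\to0$ in $L^1$.

\begin{lemma}\label{lem:flow}
Let $v$ be admissible. There is a strongly continuous unitary group
$\Phi_t=\Phi^v_t$ on $L^2(\m)$ with the following properties.
\begin{enumerate}[label=\normalfont(\roman*),nosep]
\item Every $f\in\Lip_c(Y)$ has an approximating sequence. Every
$G\in\Lip_c([0,1]\times Y)$ satisfies
$\|G_t-\Phi_tf\|_1\le\|G_0-f\|_1+\|R_vG\|_1$.
\item $\Phi_tf-f=-\int_0^t\Phi_sX_vf\dd s$ for $f\in\Lip_c(Y)$, and
$\Phi^v_{-t}=\Phi^{-v}_t$.
\item $\Phi_tf=f\circ T_t^{-1}$, where $T_t$ is invertible and preserves $\m$.
Almost everywhere, $\pi(T_ty)=\pi y+tv$ and $\sfd(y,T_ty)\le|t|\|v\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take sections $S_n\ni v$ with diameters $a_n\to0$. For $f\le0$ and fixed $\eta$,
the functions $G^n$ of Lemma~\ref{lem:section} satisfy $R_vG^n\le\eta a_n$. By
\eqref{div}, $\iint R_vG^n=\iint R_{\beta_0}G^n\to0$. So they form an
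approximating sequence. A general $f$ is a difference of non-positive functions.

For $G\in\Lip_c([0,1]\times Y)$, applying \eqref{div} to $|G_t|$ gives
$\big|\|G_t\|_1-\|G_0\|_1\big|\le\|R_vG\|_1$. Applied to differences, this shows
that all approximating sequences for $f$ converge in $C([0,1];L^1)$ to one limit
$\Phi_tf$, and that (i) holds. Sums and products of approximating sequences are
approximating sequences. Hence $\Phi_t$ is linear and multiplicative, and it
preserves integrals by \eqref{div}. It therefore extends to an isometry of $L^1$
and of $L^2$. Shifting and reversing time in (i) gives $\Phi_{s+t}=\Phi_s\Phi_t$
and $\Phi_t^{-v}\Phi_t^v=\mathrm{id}$, so $\Phi$ extends to a unitary group.

If $G^n$ approximates $\varphi$, then
$\frac{\mathrm d}{\mathrm dt}\int fG^n_t=\int(fR_vG^n+G^nX_vf)$. In the limit,
$\int f(\Phi_t\varphi-\varphi)=\int_0^t\!\int X_vf\,\Phi_s\varphi$, which is (ii)
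by unitarity. A multiplicative unitary operator on a standard measure space is
induced by an invertible measure-preserving map. The bound on $\sfd(y,T_ty)$
follows from (ii), applied to countably many truncated distance functions. The
formula for $\pi\circ T_t$ holds because $R_v(\pi-tv)=0$, so that $(\pi-tv)G^n$
approximates $\pi\varphi$.
\end{proof}

\subsection{Commutation with the least curved directions}

We say that an admissible $v$ \emph{commutes with} $w\in V$ if
\begin{equation}\label{comm}
\int X_w\varphi\;\Phi^v_tf\dd\m=-\int\varphi\;\Phi^v_tX_wf\dd\m
\qquad\text{for all }\varphi,f\in\Lip_c(Y),\ t\in[0,1].
\end{equation}
This condition is linear in $w$.

\begin{proposition}\label{prop:flat}
Let $S_n$ be sections with diameters $a_n\to0$, and let $v,\beta_n\in S_n$. If
$(\beta_n-v)/a_n\to w$, then $v$ commutes with $w$.
\end{proposition}

\begin{proof}
Let $\beta_{0,n}$ be given by Lemma~\ref{lem:section}. Along a subsequence, both
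$(\beta_n-\beta_{0,n})/a_n$ and $(v-\beta_{0,n})/a_n$ converge. By linearity, and
since $\beta_n=v$ is allowed, it suffices to prove \eqref{comm} when $w$ is the
limit of $w_n:=(\beta_n-\beta_{0,n})/a_n$. For $f\in\Lip_c(Y)$ define the
functional
\[
\mu_f(\varphi):=-\int_0^1\!\!\int\Phi_tf\;X_w\varphi,\qquad
\varphi\in\Lip_c([0,1]\times Y).
\]

\smallskip\noindent\textbf{Step 1} (a one-sided bound). Let $f\le0$, and let
$\eta$ and $G^n$ be as in Lemma~\ref{lem:section}. Then
\[
X_{w_n}G^n=\frac{R_{\beta_n}G^n-R_{\beta_{0,n}}G^n}{a_n}\le\eta+\omega_n,\qquad
\omega_n:=\frac{|R_{\beta_{0,n}}G^n|}{a_n}.
\]
Fix $c\in\R$. If $F\in C^1(\R)$ satisfies $F(0)=0$, $0\le F'\le1$ and $F'(c)=0$,
then $X_{w_n}F(G^n)\le\eta F'(G^n)+\omega_n$. Integrate by parts against
$\varphi\ge0$, let $n\to\infty$ along a subsequence, and then let $F$ tend
uniformly to the identity. We obtain
\begin{equation}\label{oneside}
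\mu_f\le\eta\,\mathbf 1_{\{\Phi f\ne c\}}\dd t\dd\m+\omega,\qquad
\omega\ge0,\quad\|\omega\|\le\frac3\eta\int|df|^2 ,
\end{equation}
for some measure $\omega$. So $\mu_f$ is a Radon measure. It has compact support
and total mass zero. Taking $c=0$ and $\eta=2C(\|f\|_\infty+\Lip f)$, we get
\begin{equation}\label{mass}
\|\mu_f\|\le C'(\|f\|_\infty+\Lip f)\,\m\{f\ne0\}.
\end{equation}
By splitting into positive and negative parts, this holds for all $f\in\Lip_c(Y)$.

\smallskip\noindent\textbf{Step 2} (locality). Let $f\in\Lip_c(Y)$ and
$b=\|f\|_\infty$. Let $\vartheta\ge0$ be a cut-off equal to $1$ on a ball so large
that it contains $\supp f$ and $\Phi\vartheta=1$ near $\supp\mu_f$. There
$\mu_f=\mu_{f-b\vartheta}$. Apply \eqref{oneside} to $f-b\vartheta$ with $c=-b$,
and let $\eta\to\infty$. We find that $\mu_f(E)\le0$ whenever $E$ is negligible or
contained in $\{\Phi f=0\}$. The same is true for $-f$. Hence $\mu_f$ has a
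density, which vanishes almost everywhere on $\{\Phi f=0\}$. Let $Df(t,y)$ be the
value of this density at $(t,T_ty)$. Then $D$ is linear, and $Df(t,y)=0$ for
almost every $t$ and almost every $y\in\{f=0\}$.

If $f=\langle p,\pi\rangle+\mathrm{const}$ on a large ball, then
$\Phi_tf=\langle p,\pi-tv\rangle+\mathrm{const}$ on a slightly smaller ball, where
$\mu_f$ has density $\langle p,w\rangle$ by \eqref{div}. Consequently, for every
bounded measurable set $E\subset Y$,
\begin{equation}\label{local}
f=f'+\langle p,\pi\rangle+\mathrm{const}\text{ on }E
\quad\Longrightarrow\quad Df=Df'+\langle p,w\rangle\text{ a.e. on }[0,1]\times E .
\end{equation}

\smallskip\noindent\textbf{Step 3} (identification). On a ball $B$ of radius at
most $1$, the function $f$ agrees up to a constant with a function $f'$ supported
in $2B$ such that $\|f'\|_\infty+\Lip f'\le C\Lip f$. By \eqref{mass},
\eqref{local} and doubling, $\int_B\int_0^1|Df|\le C\Lip f\,\m(B)$. Lebesgue's
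differentiation theorem gives $\int_0^1|Df(t,y)|\dd t\le C\Lip f$ for almost every
$y$.

Let $\delta>0$. By differentiability, almost all of $Y$ is covered by countably
many bounded sets $E$ on each of which, for some $p$, the function
$f-\langle p,\pi\rangle$ is $\delta$-Lipschitz and $|df-p|\le\delta$. Extend this
function from $E$ to a $2\delta$-Lipschitz $f'\in\Lip_c(Y)$. By \eqref{local} and
the last bound, $\int_0^1|Df(t,y)-X_wf(y)|\dd t\le C\delta$ almost everywhere on
$E$. Thus $Df=X_wf$, that is, $\mu_f$ has density $\Phi_tX_wf$. This gives
\eqref{comm} for almost every $t$, and for every $t$ by continuity.
\end{proof}

\subsection{Vanishing of the brackets}

\begin{lemma}\label{lem:span}
Let $\omega$ be an alternating bilinear form on $V$. Suppose that
$\sup_{\beta\in S_n}|\omega(v,\beta)|=o(a_n)$ whenever $S_n$ are sections
containing a fixed $v$, with diameters $a_n\to0$. Then $\omega=0$.
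\end{lemma}

\begin{proof}
We may assume $k=\dim V\ge2$. The map $u=\nabla H$ is locally bounded and locally
of bounded variation. We use the standard facts on such maps from
\cite[Chapter~3]{AFP00}. Let $u^*$ be the precise representative, which equals
$(u^++u^-)/2$ at jump points. We claim that the measures $\omega(u^*,D_iu)$
vanish. Almost every $\ell$, with respect to $|Du|$, is a point of approximate
continuity or an approximate jump point. The blow-up of $H$ at $\ell$ is the
support function of $\partial H(\ell)$. So $\partial H(\ell)$ is a point in the
first case, and the segment $[u^-,u^+]$ in the second.

\smallskip\noindent\textbf{Case 1} ($\partial H(\ell)=[v,v']$, $v\neq v'$). Choose
$\xi$ with $\langle\xi,v-v'\rangle=1$. As $\tau\downarrow0$,
\[
L_{\ell+\tau\xi}(\beta)=L_\ell(\beta)+\tau\langle\xi,v-\beta\rangle+o(\tau),
\]
with an error independent of $\beta$. Fix $\delta\in(0,1)$. For small $\tau$, the
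section $S(\ell+\tau\xi,\tau\delta)$ therefore contains $v$ and
$v+\frac\delta2(v'-v)$, and has diameter at most $2\delta|v'-v|$. Letting
$\delta\to0$, the hypothesis gives $\omega(v,v')=0$. The jump part of $D_iu$ is
parallel to $u^+-u^-$, so the claim holds on the jump set.

\smallskip\noindent\textbf{Case 2} ($\partial H(\ell)=\{v\}$ and
$\ell\in\supp|Du|$). Let $h=h_{\ell,v}$ and $\theta_r=\max_{|p|\le2r}h(p)$, so that
$0<\theta_r=o(r)$. If $|p|\le r$ and $\beta\in\partial H(\ell+p)$, then
$L_\ell(\beta)=\langle p,\beta-v\rangle-h(p)\le h(2p)\le\theta_r$. Thus $u$ maps
$B_r=B(\ell,r)$ into $S(\ell,\theta_r)$. By \eqref{h}, this section lies within
distance $\theta_r/r$ of $v$. The hypothesis and the divergence theorem give
\[
|\omega(v,D_iu(B_r))|=o(r^{k-2}\theta_r).
\]
On the other hand, $h$ is non-negative and subharmonic, and
$h(p)\le\langle\nabla h(p),p\rangle$. Hence $\theta_r$ is at most a constant times
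the mean of $h$ on $\{|p|=4r\}$, and this is at most $Cr^{2-k}|Du|(B_{5r})$. For
any Radon measure, at almost every point, the masses of $B_{5r}$ and $B_r$ are
comparable along some sequence $r\to0$. Differentiation of measures now proves the
claim.

\smallskip
Write $\omega(x,y)=\langle Jx,y\rangle$ and $b=Ju$. Since $Du$ is symmetric and $J$
is skew, $\operatorname{div}b=0$. The product rule gives
$\operatorname{div}(u_ib)=\omega(u^*,D_iu)=0$. Test this with
$(1-H(\ell))_+(J\ell)_i$ and sum over $i$. As $\langle b,\nabla H\rangle=0$, we get
\[
0=\int(1-H)_+\langle u,Jb\rangle\dd\ell=-\int(1-H)_+|Ju|^2\dd\ell .
\]
By homogeneity, $J\nabla H=0$ almost everywhere. Since $H$ is not constant along
any line, $J=0$.
\end{proof}

\begin{proposition}\label{prop:weak}
For all $v,w\in V$ and $\varphi,f\in\Lip_c(Y)$,
\[
\omega(v,w):=\int\big(X_v\varphi\,X_wf-X_w\varphi\,X_vf\big)\dd\m=0 .
\]
\end{proposition}

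\begin{proof}
If $v$ commutes with $w$, then \eqref{comm} and \eqref{div} give
\[
\int X_w\varphi\,(\Phi_tf-f)=-\int(\Phi_{-t}\varphi-\varphi)\,X_wf .
\]
Divide by $t$ and let $t\to0$. By Lemma~\ref{lem:flow}(ii), $\omega(v,w)=0$. By
Proposition~\ref{prop:flat} and compactness, $\omega$ satisfies the hypothesis of
Lemma~\ref{lem:span}.
\end{proof}

\section{Commutation of the flows}\label{sec:strong}

By Alexandrov's theorem, almost every $\ell$ is an \emph{Alexandrov point}: with
$v=\nabla H(\ell)$ and some symmetric matrix $A\ge0$,
\[
h_{\ell,v}(p)=q(p)+o(|p|^2),\qquad q(p):=\tfrac12\langle Ap,p\rangle,\qquad
\partial H(\ell+p)\subset v+Ap+o(|p|).
\]
We fix such a point and write $h=h_{\ell,v}$, $R=R_v$ and $\Phi=\Phi^v$. For each
$p$, choose $v+\eps w_\eps(p)\in\partial H(\ell+\eps p)$. As $\eps\to0$,
\begin{equation}\label{alex}
w_\eps(p)\to Ap,\qquad L_\ell(v+\eps w_\eps(p))=\eps^2(q(p)+o(1)).
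\end{equation}
Since $h(p)\le C|p|^2$, the section $S(\ell,\theta)$ has diameter
$O(\sqrt\theta)$. By Proposition~\ref{prop:flat}, $v$ commutes with the range of
$A$. We will show that it commutes with all of $V$.

\subsection{Approximate solutions without concentration}

\begin{definition}
A \emph{tame family} for $f\in\Lip_c(Y)$ is a uniformly bounded family of
Lipschitz functions $G^\eps$ on $[0,1]\times Y$, supported in a fixed compact set,
such that, as $\eps\downarrow0$,
\begin{enumerate}[label=(T\arabic*),nosep]
\item $\sup_t\Lip G_t^\eps=O(1/\eps)$, $\ \|RG^\eps\|_1=O(\eps)$ and
$\|G^\eps_0-f\|_1=o(\eps)$;
\item $\int_{B_\eps}|RG^\eps|=o(\eps)$ for all sets $B_\eps\subset[0,1]\times Y$ of
measure $O(\eps)$.
\end{enumerate}
\end{definition}

The sharp constant in \eqref{energy} is needed in the next lemma.

\begin{lemma}\label{lem:tame}
There is $C_0=C_0(\ell,V)$ such that every $f\in\Lip_c(Y)$ has a tame family with
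\[
\eps|dG^\eps|\le C_0,\qquad
\limsup_{\eps\to0}\eps^{-1}\|RG^\eps\|_1\le C_0\int|df|^2\dd\m .
\]
\end{lemma}

\begin{proof}
By splitting $f$, we may assume $f\le0$. Fix $\Lambda>0$, apply
Proposition~\ref{prop:energy} to $g=\eps f$, and let $G^\eps=U/\eps$. This gives
the Lipschitz bounds. Set $r_\eps=-RG^\eps/\eps\ge0$ and $I=\int q(df)\dd\m$. For
fixed $t\in(0,1]$, inequality \eqref{energy} becomes
\begin{equation}\label{upper}
\frac{e^{-t\Lambda}}t\int_0^t\!\!\int r_\eps
+\frac\Lambda\eps\|G^\eps_0-f\|_1\le I+o(1).
\end{equation}
In particular, $r_\eps$ is bounded in $L^1$ and $G^\eps\to\Phi f$ in $L^1$. We
claim that, for any sets $B_\eps$ of measure $O(\eps)$,
\begin{equation}\label{lower}
\liminf_{\eps\to0}\int_{([0,t]\times Y)\setminus B_\eps}r_\eps\ge tI .
\end{equation}

By \eqref{sub} and \eqref{alex}, for each fixed $p$ we have
\begin{equation}\label{point}
X_{w_\eps(p)}G^\eps\le r_\eps+q(p)+o(1)
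\end{equation}
almost everywhere, with a uniform error. Let $M>1$. We have
$\int_{B_\eps}|dG^\eps|=O(1)$ and $w_\eps(p)-w_\eps(Mp)/M\to0$. So \eqref{point},
applied to $Mp$, gives
\[
\int_{B_\eps}\big(X_{w_\eps(p)}G^\eps\big)_+\le\frac1M\|r_\eps\|_1+o(1).
\]
As $M$ is arbitrary, the left-hand side tends to $0$. Hence, for
$0\le\varphi\in\Lip_c([0,t]\times Y)$,
\[
\liminf_{\eps\to0}\int_{B_\eps^c}\varphi\,r_\eps
\ge\lim_{\eps\to0}\iint\varphi\big(X_{w_\eps(p)}G^\eps-q(p)\big)
=\iint\varphi\big(\langle\Phi\,df,Ap\rangle-q(p)\big).
\]
In the last step we integrated by parts and used that $v$ commutes with $Ap$. Sum
this over finitely many pairs $(\varphi_j,p_j)$ with $\sum\varphi_j\le1$, and take
the supremum. Since $\sup_p(\langle P,Ap\rangle-q(p))=q(P)$, the right-hand side
becomes $\int_0^t\!\int q(\Phi\,df)=tI$. This proves \eqref{lower}.

Combine \eqref{upper} with \eqref{lower} for $B_\eps=\emptyset$, and let $t\to0$.
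This shows that $\|G_0^\eps-f\|_1=o(\eps)$ for every $\Lambda$. Also
$\limsup\|r_\eps\|_1\le e^\Lambda I$. We can therefore let
$\Lambda=\Lambda_\eps\to0$ so slowly that $\|G_0^\eps-f\|_1=o(\eps)$ and
$\limsup\|r_\eps\|_1\le I$. The proof of \eqref{lower} applies unchanged to this
family, and with $t=1$ it gives (T2).
\end{proof}

Functions of $\pi-tv$ solve the transport equation exactly, and every Lipschitz
function is close to a function of $\pi$ at small scales. This lets us make the
error arbitrarily small relative to $\eps$.

\begin{lemma}\label{lem:small}
For $f\in\Lip_c(Y)$ and $\delta>0$, there are a tame family $G^\eps$ for $f$ and
sets $B_\eps$ of measure $O(\eps)$ such that, for small $\eps$,
\[
\|RG^\eps\|_1\le\delta\eps,\qquad
\eps|dG^\eps|\le2C_0\quad\text{outside }B_\eps .
\]
\end{lemma}

\begin{proof}
Let $(x_i)$ be a maximal $r$-separated subset of $\supp f$. Set
\[
\psi_i=(2-\sfd(x_i,\cdot)/r)_+,\qquad
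f_i=\big(1\wedge(3-\sfd(x_i,\cdot)/r)_+\big)(f-\alpha_i\circ\pi),
\]
where $\alpha_i$ is the affine function minimising
\[
\int_{B(x_i,3r)}\big(|df-d\alpha_i|^2+r^{-2}|f-\alpha_i\circ\pi|^2\big)\dd\m .
\]
Let $e_r(y)$ be the mean of the same integrand over $B(y,4r)$, with $\alpha_i$
replaced by the first order expansion of $f$ at $y$. The functions $e_r$ are
uniformly bounded, have uniformly bounded supports, and tend to $0$ almost
everywhere. Comparing for $y$ in the disjoint balls $B(x_i,r/2)$, we get
$\sum_i\int|df_i|^2\le C\int e_r\to0$. Fix $r$ so that
$C_0\sum_i\int|df_i|^2<\delta/2$.

Let $\varsigma$ be a smooth function on $[0,\infty)$ with
$0\le s\varsigma(s)\le1$, and $s\varsigma(s)=1$ for $s\ge1/2$. Define
\[
\mathcal F(z,(a_i),(b_i)):=\varsigma\Big(\sum_jb_j^2\Big)
\sum_ib_i^2\big(\alpha_i(z)+a_i\big).
\]
We always have $\sum_i|\partial_{a_i}\mathcal F|\le1$. The function
$s=\sum_j\psi_j^2$ is at least $1$ on $\supp f$, and $\alpha_i\circ\pi+f_i=f$ where
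$\psi_i\ne0$. So, at every point of the form $(\pi y,(f_i(y)),(\psi_i(y)))$,
\begin{equation}\label{exact}
\mathcal F=s\varsigma(s)f=f,\qquad
\partial_{b_i}\mathcal F=2\psi_if\,\big(\varsigma(s)+s\varsigma'(s)\big)=0 .
\end{equation}

Take the families $F_i^\eps$ and $\Psi_i^\eps$ given by Lemma~\ref{lem:tame} for
$f_i$ and $\psi_i$, and let
\[
G^\eps:=\mathcal F\big(\pi-tv,(F_i^\eps),(\Psi_i^\eps)\big).
\]
By the chain rule, this is a tame family for $f$. Let $B_\eps$ be the set where
some $|F_i^\eps-\Phi f_i|$ or $|\Psi_i^\eps-\Phi\psi_i|$ exceeds a fixed
$\kappa>0$. Its measure is $O(\eps)$ by Lemma~\ref{lem:flow}(i). By
Lemma~\ref{lem:flow}(iii), $(\pi-tv,(\Phi f_i),(\Phi\psi_i))$ is almost everywhere
a point of the form in \eqref{exact}. Given $\delta'>0$, we can thus choose
$\kappa$ so that $\sum_i|\partial_{b_i}\mathcal F|\le\delta'$ outside $B_\eps$.
There,
\[
\eps|dG^\eps|\le(1+\delta')C_0+O(\eps),\qquad
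|RG^\eps|\le\sum_i|RF_i^\eps|+\delta'\sum_i|R\Psi_i^\eps| .
\]
On $B_\eps$ we use (T2). It remains to take $\delta'$ small.
\end{proof}

\subsection{The commutator estimate}

\begin{proposition}\label{prop:strong}
If $\ell$ is an Alexandrov point, then $v=\nabla H(\ell)$ commutes with every
$w\in V$. If $v'$ is the gradient at another Alexandrov point, then the groups
$\Phi^v$ and $\Phi^{v'}$ commute.
\end{proposition}

\begin{proof}
Let $G,G'\in\Lip_c([0,t]\times Y)$. By \eqref{div}, the function
$s\mapsto\int G'_sX_wG_s$ is Lipschitz and $X_wG_s$ is weakly continuous in $s$.
Difference quotients then show that its derivative is
$\int(\partial_sG'X_wG-\partial_sG\,X_wG')$ almost everywhere. By
Proposition~\ref{prop:weak}, we may replace $\partial_s$ by $R$:
\begin{equation}\label{identity}
\Big[\int G'_sX_wG_s\dd\m\Big]_{s=0}^{s=t}
=\int_0^t\!\!\int\big(RG'\,X_wG-RG\,X_wG'\big).
\end{equation}

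Let $G=G^\eps$ be given by Lemma~\ref{lem:small} for $f$. Let
$G'_s=\tilde G^\eps_{t-s}$, where $\tilde G^\eps$ is given by the same lemma for
$\varphi$ and the Alexandrov point $-\ell$. Outside the two exceptional sets, the
right-hand side of \eqref{identity} contributes at most $4C_0|w|\delta$ in
absolute value. On these sets, it contributes $o(\eps)\,O(1/\eps)$ by (T1) and
(T2). Next, by (T1),
\[
\int G_0'X_wG_0=\int G'_0X_wf-\int(G_0-f)X_wG_0'
\longrightarrow\int\Phi_{-t}\varphi\;X_wf ,
\]
and in the same way $\int G'_tX_wG_t\to-\int X_w\varphi\,\Phi_tf$. Letting
$\eps\to0$ and then $\delta\to0$ proves \eqref{comm}.

Now let $G^n$ and $G'^n$ be approximating sequences for $f$ and $\varphi$, both
with velocity $v'$. Since $v$ commutes with $v'$,
\[
\frac{\mathrm d}{\mathrm ds}\int G'^n_s\,\Phi^v_tG^n_s
=\int\big(R_{v'}G'^n\;\Phi^v_tG^n_s+G'^n_s\;\Phi^v_tR_{v'}G^n\big).
\]
In the limit,
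$\int\Phi_s^{v'}\varphi\;\Phi^v_t\Phi_s^{v'}f=\int\varphi\,\Phi^v_tf$ for
$s,t\in[0,1]$. Hence the groups commute.
\end{proof}

\section{Flats and their consequences}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{A}]
Take the linearised tangent of Proposition~\ref{prop:lin}, which gives 1). As $H$
is not constant along any line, there is a basis $v_1,\dots,v_k$ of $V$ made of
gradients at Alexandrov points. For $w=\sum w_iv_i$, let
$T^w=T^{v_1}_{w_1}\circ\dots\circ T^{v_k}_{w_k}$. By
Proposition~\ref{prop:strong}, $T^{w+w'}=T^w\circ T^{w'}$ almost everywhere. These
maps preserve $\m$ and satisfy $\pi\circ T^w=\pi+w$.

By Lemma~\ref{lem:flow}(ii), for $f\in\Lip_c(Y)$ the map $w\mapsto f\circ T^w$ is
of class $C^1$ with values in $L^2$, and its derivative in the direction $u$ is
$(X_uf)\circ T^w$. Hence $|f\circ T^w-f\circ T^{w'}|\le\Lip f\,\|w-w'\|$. Using
countably many truncated distance functions, we find that, for almost every $y$
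and all $w,w'$ with rational coordinates,
\[
\sfd(T^wy,T^{w'}y)\le\|w-w'\| .
\]
Equality holds because $\pi$ is $1$-Lipschitz. So $\pi y+w\mapsto T^wy$ extends to
a flat $\sigma_y$ through $y$. Such points $y$ are dense, and 2) follows from the
Arzel\`a--Ascoli theorem.

Equip $Z$ with the topology of locally uniform convergence, which makes it locally
compact and separable. The Borel map $y\mapsto(\pi y,\sigma_y)$ has evaluation as
a left inverse. It pushes $\m$ forward to a Radon measure on $V\times Z$. For
rational $w$, we have $\sigma_{T^wy}=\sigma_y$ almost everywhere. So this measure
is invariant under a dense set of translations of $V$, and therefore has the form
$\mathcal L^k\otimes\nu$. This proves 3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We first show that a Carnot group $\mathbb G$ which is bi-Lipschitz equivalent to
a $\CD(0,N)$ space is abelian. By homogeneity, the tangent $Y$ of that space given
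by Theorem~\ref{A} is again bi-Lipschitz equivalent to $\mathbb G$. Let $r$ be the
rank of $\mathbb G$. Its $r$ horizontal coordinates are Lipschitz functions on
$Y$, and each non-zero linear combination of them has positive slope everywhere.
So their differentials are independent, and $k\ge r$. A flat gives a bi-Lipschitz
embedding $\R^k\to\mathbb G$. By Pansu's theorem \cite{Pan89}, it has at some
point an injective differential, whose image is a $k$-dimensional abelian
subalgebra of the first layer. Hence the whole first layer is abelian, and so is
$\mathbb G$.

By (F1), this proves 1). In 2), the open set contains a regular point, where the
tangent of $M$ is a Carnot group of rank less than its dimension \cite{Bel96}.
This group is not abelian, so 2) follows from 1).

In 3), doubling implies that the group has polynomial growth, so it is virtually
nilpotent \cite{Gro81}. Its asymptotic cone is a Carnot group, which is abelian
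only if the group is virtually abelian \cite{Pan83}. This cone is bi-Lipschitz
equivalent to a blow-down of the $\CD(0,N)$ space, and the first paragraph applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The gradients at Alexandrov points with invertible $A$ span $V$. Otherwise
$\langle\xi,\nabla H\rangle$ would vanish on this set for some $\xi\ne0$, and we
would have $A\xi=0$ at its density points. Choose the basis $v_1,\dots,v_k$ in the
proof of Theorem~\ref{A} among these gradients.

For such a $v$, convexity gives $h(p)\ge c|p|^2$ on bounded sets. Let
$f\in\Lip_c(Y)$, $f\le0$, and let $G^\eps$ be as in the proof of
Lemma~\ref{lem:tame}. By \eqref{sub}, $c|dG^\eps|^2\le r_\eps$, so $dG^\eps$ is
bounded in $L^2$. For almost every $t\in[0,1]$, a subsequence of $dG_t^\eps$ is
bounded in $L^2(\m)$, and it converges weakly to $\Phi_t\,df$ by
Proposition~\ref{prop:strong}. By Mazur's lemma, the Poincar\'e inequality passes
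to the pair $(\Phi_tf,\Phi_t\,df)$. The mean oscillation of $\Phi_tf$ on any ball
of radius $r$ is thus at most $Cr\|df\|_\infty$. So $\Phi_tf$ is Lipschitz, with
\[
d\Phi_tf=\Phi_t\,df,\qquad\Lip\Phi_tf\le C\|df\|_\infty .
\]
By linearity, continuity and iteration, and by the same argument for $-v$, this
holds for all $f\in\Lip_c(Y)$ and all $t\in\R$.

It follows that the maps $T^w$, for rational $w$, are uniformly Lipschitz on a set
of full measure. Hence, for each $w\in V$, the map $y\mapsto\sigma_y(w)$ agrees
almost everywhere with a Lipschitz map $P:Y\to Y$. For almost every $y$, the map
$P$ is constant on the flat $\sigma_y$. So $d(f\circ P)=0$ almost everywhere for
every Lipschitz $f$, and $P$ is constant by the Poincar\'e inequality. Thus almost
all the flats $\sigma_y$ coincide. Their common image is closed and dense, so
$\pi$ is an isometry. The statement on the measure follows from
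Theorem~\ref{A}, 3).
\end{proof}

\begin{thebibliography}{BMRT24}\small

\bibitem[AFP00]{AFP00} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of
bounded variation and free discontinuity problems}, Oxford, 2000.

\bibitem[AGS14]{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, Calculus and heat flow
in metric measure spaces and applications to spaces with Ricci bounds from below,
\emph{Invent. Math.} 195 (2014).

\bibitem[Bel96]{Bel96} A.~Bella\"iche, The tangent space in sub-Riemannian
geometry, \emph{Progr. Math.} 144 (1996).

\bibitem[BMRT24]{BMRT24} S.~Borza, M.~Magnabosco, T.~Rossi, K.~Tashiro, Measure
contraction property and curvature-dimension condition on sub-Finsler Heisenberg
groups, arXiv:2402.14779.

\bibitem[BT23]{BT23} S.~Borza, K.~Tashiro, Measure contraction property, curvature
exponent and geodesic dimension of sub-Finsler $\ell^p$-Heisenberg groups,
arXiv:2305.16722.

\bibitem[Che99]{Che99} J.~Cheeger, Differentiability of Lipschitz functions on
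metric measure spaces, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem[CKS16]{CKS16} J.~Cheeger, B.~Kleiner, A.~Schioppa, Infinitesimal
structure of differentiability spaces, and metric differentiation, \emph{Anal.
Geom. Metr. Spaces} 4 (2016). Numbering as in arXiv:1503.07348.

\bibitem[CET94]{CET94} P.~Constantin, W.~E, E.~Titi, Onsager's conjecture on the
energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.}
165 (1994).

\bibitem[DL89]{DL89} R.~DiPerna, P.-L.~Lions, Ordinary differential equations,
transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

\bibitem[Gig22]{Gig22} N.~Gigli, On the regularity of harmonic maps from
$\mathsf{RCD}(K,N)$ to $\mathsf{CAT}(0)$ spaces and related results,
arXiv:2204.04317.

\bibitem[GMR15]{GMR15} N.~Gigli, A.~Mondino, T.~Rajala, Euclidean spaces as weak
tangents of infinitesimally Hilbertian metric measure spaces with Ricci curvature
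bounded below, \emph{J. Reine Angew. Math.} 705 (2015).

\bibitem[GM15]{GM15} N.~Gigli, S.~Mosconi, The abstract Lewy--Stampacchia
inequality and applications, arXiv:1401.4911.

\bibitem[Gro81]{Gro81} M.~Gromov, Groups of polynomial growth and expanding maps,
\emph{Publ. Math. IH\'ES} 53 (1981).

\bibitem[Jui09]{Jui09} N.~Juillet, Geometric inequalities and generalized Ricci
bounds in the Heisenberg group, \emph{Int. Math. Res. Not.} (2009).

\bibitem[Jui21]{Jui21} N.~Juillet, Sub-Riemannian structures do not satisfy
Riemannian Brunn--Minkowski inequalities, \emph{Rev. Mat. Iberoam.} 37 (2021).

\bibitem[Li26]{Li26} S.~Li, The measure contraction property and rectifiability,
arXiv:2610.39083.

\bibitem[LV09]{LV09} J.~Lott, C.~Villani, Ricci curvature for metric-measure
spaces via optimal transport, \emph{Ann. of Math.} 169 (2009).

\bibitem[MMR25]{MMR25} M.~Magnabosco, A.~Mondino, T.~Rossi, On the rectifiability
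of $\CD(K,N)$ and $\MCP(K,N)$ spaces with unique tangents, preprint, 2025.

\bibitem[MR26]{MR26} M.~Magnabosco, T.~Rossi, Sub-Finsler Carnot groups do not
satisfy the curvature-dimension condition, arXiv:2612.07494.

\bibitem[MN19]{MN19} A.~Mondino, A.~Naber, Structure theory of metric measure
spaces with lower Ricci curvature bounds, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem[MS21]{MS21} A.~Mondino, D.~Semola, Weak Laplacian bounds and minimal
boundaries in non-smooth spaces with Ricci curvature lower bounds,
arXiv:2107.12344.

\bibitem[NP25]{NP25} D.~Navarro, J.~Pan, Universal non-CD of sub-Riemannian
manifolds, preprint, 2025.

\bibitem[Nel59]{Nel59} E.~Nelson, Analytic vectors, \emph{Ann. of Math.} 70 (1959).

\bibitem[Pan83]{Pan83} P.~Pansu, Croissance des boules et des g\'eod\'esiques
ferm\'ees dans les nilvari\'et\'es, \emph{Ergodic Theory Dynam. Systems} 3 (1983).

\bibitem[Pan89]{Pan89} P.~Pansu, M\'etriques de Carnot--Carath\'eodory et
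quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.} 129
(1989).

\bibitem[Raj12]{Raj12} T.~Rajala, Interpolated measures with bounded density in
metric spaces satisfying the curvature-dimension conditions of Sturm, \emph{J.
Funct. Anal.} 263 (2012).

\bibitem[RS23]{RS23} L.~Rizzi, G.~Stefani, Failure of curvature-dimension
conditions on sub-Riemannian manifolds via tangent isometries, \emph{J. Funct.
Anal.} 285 (2023).

\bibitem[Stu06]{Stu06} K.-T.~Sturm, On the geometry of metric measure spaces I,
II, \emph{Acta Math.} 196 (2006).

\bibitem[Vil09]{Vil09} C.~Villani, \emph{Optimal transport: old and new},
Springer, 2009.

\end{thebibliography}
\end{document}
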